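\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[The thin-layer limit of a $Q$-tensor model for smectics]{Line energies and focal conic domains in the thin-layer limit of a $Q$-tensor model for smectic-A liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

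\begin{abstract}
We determine a thin-layer limit of the three-dimensional smectic-A model of Xia, MacLachlan, Atherton and Farrell, which couples a real density variation $u$ to a tensor order parameter $Q$. No assumption is made on the amplitude of $u$, on dislocations or on orientability. On the logarithmic scale the excess energy $\Gamma$-converges to an explicit weighted length of defect lines. A line on which the molecules converge at an angle $\theta$ has weight $2\pi\sin^2\theta$, and a half-integer disclination has weight $\pi$. No other lines and no walls occur. As an application we prove that, for the corresponding Dirichlet data, global minimisers converge to any prescribed finite array of toric focal conic domains embedded in flat layers.
\end{abstract}
\maketitle

\section*{Introduction}

A smectic-A liquid crystal is a stack of fluid layers, with the molecules aligned along the layer normal. The layers bend easily but resist compression, so they form families of parallel surfaces. A generic family of this kind becomes singular on surfaces. What is typically seen under the microscope is a set of singular \emph{curves}, the focal conics of Friedel and Grandjean \cite{FG}. In the simplest example, the toric focal conic domain, the curves are a circle and its axis. When this domain is embedded in flat layers, the circle is a half-integer disclination and the layer normal cannot be oriented.

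Such defects are hard to describe with the complex order parameter of de Gennes \cite{dG}. This led Pevnyi, Selinger and Sluckin \cite{PSS} to use a real density, and Ball and Bedford \cite{BB} to combine it with a tensor order parameter. Xia, MacLachlan, Atherton and Farrell \cite{XMAF} computed focal conic domains with a variant of that model. Xia and Farrell \cite{XF} proved that it has minimisers and analysed its discretisation in the decoupled case, and Shi et al.\ \cite{Shi} studied its phase transitions. These works do not show that minimisers contain focal conics, nor do they identify the energy that governs the defects. The classical formula of Kl\'eman \cite{Kl} for that energy takes the geometry as given.

The closest rigorous work concerns the Aviles--Giga functional \cite{AG}, in which the smectic is described by a single-valued phase. In two dimensions, entropy methods give compactness and lower bounds on the energy scale of walls \cite{ADM,DKMO,JK}. Zero-energy states are classified in \cite{JOP}, and in \cite{GMPS} for unoriented fields. In three dimensions De Lellis \cite{DL} showed that the planar wall energy is not the correct limit; see \cite{NY} for a small-slope model. Logarithmic line energies are known for nematics \cite{Ca}, where they come from a topological obstruction. That mechanism is unavailable for the axis of a focal conic domain, which a nematic would remove by escaping into the third dimension.

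Let $\Omega\subset\R^3$ be open, bounded and convex. The free energy of \cite{XMAF,XF} is
\begin{equation*}
\mathcal J(u,Q)=\int_\Omega \frac{a_1}2u^2+\frac{a_2}3u^3+\frac{a_3}4u^4+B\Big|D^2u+q^2\Big(Q+\frac I3\Big)u\Big|^2+\frac K2|\nabla Q|^2+f_n^b(Q),
\end{equation*}
where $Q$ is symmetric and traceless, $q$ is the wave number of the layers, and
$f_n^b(Q)=l\big(-\frac12\tr Q^2-\frac13\tr Q^3+\frac12(\tr Q^2)^2\big)$.

Our main contribution is the full $\Gamma$-limit of $\mathcal J$, with its sharp constant, in a thin-layer regime. The results are stated in Section~\ref{s:main}. We derive a priori estimates in Section~\ref{s:apriori} and describe the limit configurations in Section~\ref{s:structure}. The lower and upper bounds are proved in Section~\ref{s:gamma}, and toric focal conic domains are treated in Section~\ref{s:toric}.

The method adapts the entropy idea of \cite{DKMO,JK}, but our entropies depend on the curvature of the layers and are unchanged when the director is reversed. They rest on a fact from geometrical optics: the difference of the principal curvatures, times the area element, is constant along normals. Errors are controlled by commutator estimates in the spirit of DiPerna and Lions \cite{DPL}, averaged over scales. The decomposition into rays in Section~\ref{s:structure} is modelled on the one used in optimal transport \cite{CFM}.

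We write $a\lesssim b$ if $a\le Cb$, with $C$ independent of $\e$, $q$ and the auxiliary parameters $r,\Lambda,\eta,T$. Balls are denoted by $\BB_r(x)$. We fix a smooth radial mollifier $\rho\geq0$ supported in $\BB_1$, and write $v_r=\rho_r*v$. We use standard facts on densities and rectifiable sets \cite{AFP} without comment.

\section{The limit problem}\label{s:main}

We fix $K>0$, let $\e\to0$, and take
\begin{equation}\label{regime}
a_3=-a_1=l=\e^{-2},\qquad a_2=0,\qquad B=\e^{-1}q^{-3},\qquad q=q(\e)\ge\e^{-20}.
\end{equation}
Here $\e$ is the radius of curvature at which bending the layers costs as much as melting them. The choice of $B$ keeps the Ginzburg--Landau parameter fixed: the coherence and penetration lengths are both of order $\lambda=(\e/q)^{1/2}$. Put $L=\log(1/\e)$ and $M=Q+I/3$. The excess energy $\EE_\e=\mathcal J+\frac{19}{54}\e^{-2}|\Omega|$ is
\begin{equation}\label{excess}
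\EE_\e(u,M)=\int_\Omega\frac K2|\nabla M|^2+\frac{W(M)+f(u)}{\e^2}+\frac{|q^{-2}D^2u+Mu|^2}{\lambda^2},
\end{equation}
defined for $u\in H^2(\Omega)$ and $M\in H^1(\Omega)$. Here $f(u)=\frac14u^4-\frac12u^2+\frac16\ge-\frac1{12}$. The function $W=f_n^b/l+\frac5{27}$ vanishes exactly on
\[
\PP=\{m\otimes m:|m|=1\}.
\]
It satisfies $W\gtrsim\dist^2(\cdot,\PP)$, and the reverse bound holds on bounded sets. Flat layers $u=\frac2{\sqrt3}\cos(q\,m\cdot x)$, $M=m\otimes m$ have excess energy $o(1)$.

For a Sobolev map $M=m\otimes m$ with values in $\PP$, the matrix $A_{ij}=\partial_jm_i=m_k\partial_jM_{ik}$ is defined almost everywhere. It changes sign together with $m$, and $|\nabla M|^2=2|A|^2$. The admissible space for the limit problem is
\[
\TT(\Omega)=\big\{M:\Omega\to\PP\ :\ \nabla M\in L^{2,\infty}_{\rm loc}(\Omega),\ A=A^T\text{ a.e.}\big\},
\]
where $L^{2,\infty}$ is weak $L^2$. Symmetry of $A$ means that there is no twist and no bend. It implies $Am=0$. The other two eigenvalues $\kappa_1,\kappa_2$ of $A$ are the principal curvatures of the layers, and we set
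\[
H=\kappa_1+\kappa_2,\qquad G=\kappa_1\kappa_2,\qquad \sigma=|\kappa_1-\kappa_2|.
\]

\begin{theorem}[Structure of limit configurations]\label{t:structure}
Let $M\in\TT(\Omega)$. Almost every point lies on a segment parallel to $m$, along which $M$ is constant, and each of whose ends is on $\partial\Omega$ or is a centre of curvature of the layer. Moreover $G\in L^1_{\rm loc}$, and there is a countably $1$-rectifiable set $\Gamma=\Gamma_1\sqcup\Gamma_{1/2}$ such that
\begin{equation}\label{mu}
\dv\dv M=2G\,dx+\mu,\qquad \mu=2\pi\sin^2\theta\,\HH^1|_{\Gamma_1}+\pi\,\HH^1|_{\Gamma_{1/2}} .
\end{equation}
Let $\tau$ be the unit tangent at $p\in\Gamma$, and $e_r$ the radial unit vector about the axis $\R\tau$. For $\HH^1$-a.e.\ $p$, every limit of $M(p+r\,\cdot)$ as $r\to0$ has the following form.
\begin{enumerate}
\item On $\Gamma_1$ the director is $\sin\theta\,e_r\pm\cos\theta\,\tau$, with $\theta=\theta(p)\in(0,\pi/2]$.
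\item On $\Gamma_{1/2}$ the director is $e_r$ on one side of a plane through the axis, and is constant on the other side.
\end{enumerate}
\end{theorem}

We define the line energy by
\[
\FF(M)=\mu(\Omega)=2\pi\int_{\Gamma_1}\sin^2\theta\,d\HH^1+\pi\HH^1(\Gamma_{1/2})\quad\text{for }M\in\TT(\Omega),
\]
and $\FF(M)=+\infty$ otherwise.

\begin{theorem}[$\Gamma$-convergence]\label{t:gamma}
Assume \eqref{regime}.
\begin{enumerate}
\item If $\EE_\e(u_\e,M_\e)\le CL$, then a subsequence of $M_\e$ converges in $L^2(\Omega)$ to some $M\in\TT(\Omega)$.
\item If $M_\e\to M$ in $L^2(\Omega)$, then $\liminf L^{-1}\EE_\e(u_\e,M_\e)\ge K\FF(M)$ for any $u_\e$.
\item For every $M\in\TT(\Omega)$ there are $(u_\e,M_\e)$ with $M_\e\to M$ in $L^2(\Omega)$ and $L^{-1}\EE_\e(u_\e,M_\e)\to K\FF(M)$.
\end{enumerate}
\end{theorem}

Now let $D_1,\dots,D_J$ be discs in the plane $\{x_3=0\}$, with radii $R_j$ and with disjoint closures contained in $\Omega$. Let $\phi^*=\dist(\cdot,\partial D_j)$ in the vertical cylinder over $D_j$, and $\phi^*=|x_3|$ elsewhere. Then $M^*=\nabla\phi^*\otimes\nabla\phi^*$ is an array of toric focal conic domains in flat layers. It is continuous off the circles $\partial D_j$ and their axes $Z_j$, and $|\nabla M^*|$ is bounded by a multiple of the inverse distance to these curves. Thus $M^*\in\TT(\R^3)$, and in $\Omega$
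\[
\FF(M^*)=\sum_j\Big(2\pi^2R_j+2\pi\int_{Z_j\cap\Omega}\frac{R_j^2}{R_j^2+x_3^2}\,dx_3\Big).
\]
In a tall sample each domain contributes about $4\pi^2R_j$, which agrees with the logarithmic term of Kl\'eman's formula \cite{Kl}.

\begin{theorem}[Minimisers form focal conic domains]\label{t:toric}
Let $\Omega'\Supset\Omega$ be a ball. Let $(u^b_\e,M^b_\e)$ have excess energy at most $CL$ on $\Omega'$, with $M_\e^b\to M^*$ in $L^2(\Omega')$. Let $(u_\e,M_\e)$ minimise $\mathcal J$ on $\Omega$ with these Dirichlet data on $\partial\Omega$. Then $M_\e\to M^*$ in $L^2(\Omega)$. If the data are those constructed for $M^*$ in Section~\ref{s:upper}, then also
\[
\min\mathcal J=-\tfrac{19}{54}\e^{-2}|\Omega|+K\FF(M^*)L+o(L).
\]
\end{theorem}

\begin{remark}
The minimisers exist by \cite{XF}. All three results concern the regime \eqref{regime}, in which the exponent $20$ has not been optimised. We make no claim for $a_2\ne0$ or for the fixed parameter values used in simulations.
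\end{remark}

\section{A priori estimates}\label{s:apriori}

\subsection{From the density to the director}

For a unit vector $n$, let $\mathcal U_n$ be the set of symmetric matrices $S$ with $|S-n\otimes n|<\frac14$. Fix a smooth compactly supported map $\Psi_n$ such that, for $|S-n\otimes n|\le\frac13$, the vector $\Psi_n(S)$ is the leading unit eigenvector of $S$ with $\Psi_n(S)\cdot n>0$. We take the $\Psi_n$ to be rotations of one another.

\begin{lemma}[Rigidity of plane waves]\label{l:wave}
Let $S$ be symmetric, with $\tr S=1$, $|S|\le C_0$ and leading unit eigenvector $n$. For $v\in H^2(\BB_R)$ there is $v_0=\alpha\cos(n\cdot y+\vartheta)$, $\alpha\ge0$, with
\[
\|v-v_0\|_{H^2}\le C(R,C_0)\|D^2v+Sv\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Put $\mathcal R=D^2v+Sv$ and $\delta=\|\mathcal R\|_{L^2}$. Use an eigenbasis of $S$, with eigenvalues $s_1\ge s_2\ge s_3$, so that $s_1\ge\frac13$. For $i\neq j$ we have $s_i\partial_jv=\partial_j\mathcal R_{ii}-\partial_i\mathcal R_{ij}$. Together with $s_1v=\mathcal R_{11}-\partial_1^2v$, this gives $\|s_iv\|_{H^{-2}}\lesssim\delta$ for $i=2,3$. By Ehrling's lemma, $\|v\|_{H^2}\lesssim\delta+\|v\|_{H^{-2}}$. Hence $\|D^2v+(n\otimes n)v\|_{L^2}\lesssim\delta$.

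The same identities show that the kernel of $D^2+n\otimes n$ consists of the functions $v_0$. This operator is a compact perturbation of $D^2:H^2\to L^2$, so it has closed range. The estimate follows.
\end{proof}

\begin{proposition}[Expulsion of twist and bend]\label{p:expel}
For all $(u,M)$,
\begin{equation}\label{coerc}
\EE_\e(u,M)\ge(1-o(1))\tfrac K2\|\nabla M\|_2^2+\tfrac12\e^{-2}\|W(M)\|_1-o(1).
\end{equation}
If $\EE_\e(u,M)\le CL$, then outside a boundary layer of width $O(1/q)$ there are a smooth field $N$ and a function $h\ge0$ with
\begin{equation}\label{Nbounds}
\|\nabla N\|_2\le\|\nabla M\|_2\lesssim\sqrt L,\quad \|N-M\|_2+\|\dist(N,\PP)\|_2\lesssim\e\sqrt L,\quad\|h\|_1\lesssim\e L,
\end{equation}
such that for every unit vector $n$
\begin{equation}\label{curlN}
\curl\Psi_n(N)=\curl Y+Z,\qquad |Y|\lesssim\e h,\qquad |Z|\lesssim h+|\nabla N|\one_{\{N\notin\mathcal U_n\}}.
\end{equation}
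\end{proposition}
\begin{proof}
Choose a smooth radial probability density $\varphi$, supported in some $\BB_R$, whose Fourier transform vanishes on $|k|=2$ and $|k|=4$ and equals $c_1>0$ on $|k|=1$. One may convolve $\rho$ with the normalised indicators of two suitable balls. A bar will denote convolution with $\varphi_{1/q}$. Put $N=\bar M$.

Fix a smooth $\xi$ with $\one_{\BB_R}\le\xi\le\one_{\BB_{R+1}}$, and define
\[
\gamma(x)^2=\int\xi(y)^2\big(|q^{-2}D^2u+Mu|^2+q^{-2}|\nabla M|^2\big)(x+y/q)\,dy .
\]
Define $\tilde\gamma\ge\gamma$ in the same way with $\xi=\one_{\BB_{R+1}}$. Then $|\nabla\gamma|+|\nabla N|\lesssim q\tilde\gamma$. If $\mathcal D$ denotes the integral of the last term in \eqref{excess}, then
\begin{equation}\label{gammaL2}
\|\tilde\gamma\|_2^2\lesssim\lambda^2(\mathcal D+\|\nabla M\|_2^2).
\end{equation}

\emph{The energy bound.} Fix $C_0\ge2$ so that $|N|>C_0$ implies $\overline{W(M)}\ge1$. Suppose that $|N(x)|\le C_0$ and $\gamma(x)\le\gamma_0$, where $\gamma_0$ is a small constant. Apply Lemma~\ref{l:wave} to $v(y)=u(x+y/q)$ and $S=N(x)$. By Poincar\'e's inequality, $\|D^2v+Sv\|_{L^2}\lesssim\gamma(1+\|v\|_\infty)$. Since $H^2\subset L^\infty$, we can absorb $\|v\|_\infty$ and obtain
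\begin{equation}\label{closewave}
\|v-v_0\|_\infty\lesssim\gamma(1+\alpha).
\end{equation}
The choice of $\varphi$ gives $\int\varphi f(v_0)=\frac3{32}(\alpha^2-\frac43)^2$. Hence, for small $\gamma_0$,
\[
\overline{f(u)}(x)\ge\tfrac1{16}(\alpha^2-\tfrac43)^2-C\gamma .
\]
At all other points, and in the boundary layer, we use $f\ge-\frac1{12}$. Let $X$ be the complement of the set where $|N|\le C_0$, $\gamma\le\gamma_0/2$ and $1\le\alpha\le2$. Integrating, we find for some $c>0$
\[
\int_\Omega f(u)\ge c|X|-\tfrac12\|W(M)\|_1-C\big(\|\gamma\|_1+\|\gamma\|_2^2+q^{-1}\big).
\]
Since $\lambda\le\e^{10}$, the last bracket times $\e^{-2}$ is $o(1)(1+\mathcal D+\|\nabla M\|_2^2)$. This proves \eqref{coerc}. If $\EE_\e\le CL$, it also proves the bounds on $N$ in \eqref{Nbounds}, together with
\[
|X|\lesssim\e^2L,\qquad\|\tilde\gamma\|_2^2\lesssim\lambda^2L .
\]

\emph{The curl.} Put $m=\Psi_n(N)$ and $\psi=\bar u-iq^{-1}m\cdot\nabla\bar u$. Where $\gamma\le\gamma_0$ and $|N-n\otimes n|\le\frac13$, the estimate \eqref{closewave} and the bound $|\nabla N|\lesssim q\gamma$ give
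\[
\big||\psi|-c_1\alpha\big|+q^{-1}|\nabla\psi-iqm\psi|\lesssim\gamma(1+\alpha).
\]
Let $\chi$ be a product of three smooth cutoffs of $\gamma$, $|\psi|$ and $N$. We choose them so that $\chi$ is supported in the region just described, with $c_1/4\le|\psi|\le4c_1$, and so that $\chi=1$ on $\{N\in\mathcal U_n\}\setminus X$.

On the support of $\chi$ we have $\alpha\lesssim1$ and $|\nabla|\psi||\lesssim q\gamma$, so $|\nabla\chi|\lesssim q\tilde\gamma$. The field $y=m-q^{-1}\operatorname{Im}(\nabla\psi/\psi)$ satisfies $|y|\lesssim\gamma$ and $\curl y=\curl m$ there. Therefore
\[
\curl m=\curl(\chi y)+(1-\chi)\curl m-\nabla\chi\times y .
\]
This is \eqref{curlN}, with $Y=\chi y$ and $h=|\nabla N|\one_X+q\tilde\gamma^2+\e^{-2}\gamma$. As $q\lambda^2=\e$, we have $\|h\|_1\lesssim\e L$.
\end{proof}

\begin{remark}\label{r:glue}
The proof applies in any bounded Lipschitz domain. Conclusions \eqref{Nbounds} and \eqref{curlN} also hold in a domain $\Omega'\Supset\Omega$ if $M\in H^1(\Omega')$, while $u$ is only in $H^2$ on each side of $\partial\Omega$, with energy at most $CL$ on each side. Indeed, add the $\e^2$-neighbourhood of $\partial\Omega$ to $X$, and multiply $\chi$ by a cutoff that vanishes near $\partial\Omega$ and has gradient $O(\e^{-2})$. The extra term in $Z$ is $O(\e^{-2}\gamma)$, which is already included in $h$.
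\end{remark}

From now on $\EE_\e(u_\e,M_\e)\le CL$. In the rest of this section we use only \eqref{Nbounds} and \eqref{curlN}.

\subsection{The mollified director}

Fix $U\Subset U'\Subset\Omega$, and let $g$ be the maximal function of $\one_{U'}|\nabla N|$. For $x\in U$ and $\e\le r\le r_0$, with $r_0$ small, define $\omega=\omega_r(x)\geq0$ by
\[
\omega^2=\min_{\ell\text{ affine}}\fint_{\BB_{6r}(x)}\frac{|N-\ell|^2}{r^2}
+\fint_{\BB_{6r}(x)}\Big(\frac{\dist^2(N,\PP)}{r^2}+\frac hr+\min\Big\{r^2g^4,\frac gr\Big\}\Big).
\]
Then
\begin{equation}\label{carleson}
\int_\e^{r_0}\int_U\omega_r^2\,dx\,\frac{dr}r\lesssim L .
\end{equation}
For the first term this is the $L^2$ case of Dorronsoro's inequality \cite{Do}, a consequence of Plancherel's theorem. For the next two terms it follows from \eqref{Nbounds}. For the last it follows from $\int_0^\infty\min\{r^2g^4,g/r\}\,dr/r\lesssim g^2$ and the maximal theorem. Thus $\int_U\omega_r^2$ is bounded at most scales.

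Define $\omega_0$ like $\omega$, with radius $4r$ in place of $6r$. Call a point \emph{regular} if $r\omega_0\le c_0$, where $c_0$ is a small constant. Let $\chi$ now denote the convolution of $\rho_r$ with the indicator of the regular points. Then
\begin{equation}\label{chi}
|\nabla\chi|\lesssim r^{-1},\qquad r^{-1}\lesssim\omega\ \text{ where }\chi<1,\qquad|\nabla N_r|\lesssim r^{-1}+\omega .
\end{equation}

\begin{lemma}[Commutator estimates]\label{l:comm}
Let $x$ be within $2r$ of a regular point. On $\BB_r(x)$ the matrix $N_r$ has a smooth leading unit eigenvector $m$. With $A=\nabla m$ and $\omega=\omega(x)$, we have on this ball $|A|\lesssim\min\{g,r^{-1}\}$ and
\begin{gather}
r|A|^2+r|\nabla A|+\big||\nabla N_r|-\sqrt2|A|\big|\lesssim\omega,\label{comm1}\\
|\curl m|+r|\nabla\curl m|\lesssim r\omega(|A|+\omega).\label{comm2}
\end{gather}
\end{lemma}
\begin{proof}
Scale to $r=1$, and let $x_0$ be the regular point. We prove the estimates on $\BB_3(x_0)$ with $\omega_0=\omega_0(x_0)\lesssim\omega(x)$. Write $N=\ell+k$ on $\BB_4(x_0)$, with $\ell$ the optimal affine function, and put $s=|\nabla\ell|$. Then $N_1-\ell=O(\omega_0)$ in $C^3$. Since $|\nabla N_1(x_0)|\lesssim g$ throughout $\BB_4(x_0)$, the last term of $\omega_0^2$ gives $s^2\lesssim\omega_0\le c_0$.

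Consequently $\ell$ and $N_1$ are uniformly close to some $n\otimes n$, and we can take $m=\Psi(N_1)$ with $\Psi=\Psi_n$. This gives $|A|\lesssim|\nabla N_1|$ and $|A|^2+|\nabla A|\lesssim\omega_0$.

Next, $\ell-\Psi(\ell)\otimes\Psi(\ell)$ is $O(\omega_0)$ in $L^2$, because $N$ is close to $\PP$. Its second derivatives are $O(s^2)$, so its gradient is $O(\omega_0)$. This proves \eqref{comm1}, and also $s\lesssim|A|+\omega_0$.

If $N(y)\notin\mathcal U_n$, then $1\lesssim|N(y)-N_1(x_0)|\lesssim g(y)$. So $|\nabla N|\one_{\{N\notin\mathcal U_n\}}\lesssim\min\{g^4,g\}$. By \eqref{curlN} and $\e\le r$, the field $\curl(\rho*\Psi(N))$ is therefore $O(\omega_0^2)$ in $C^1$.

It remains to bound the first and second derivatives of $\rho*\Psi(N)-\Psi(N_1)$. Expand $\Psi$ to second order about $\ell(x_0)$. The affine part contributes nothing. The quadratic part contributes a constant when $k=0$, so in general its derivatives are $O(\omega_0(s+\omega_0))$. The Taylor remainder at $N$ is $O(s^3+|k|^2)$ pointwise, and the remainder at $N_1$ is $O((s+\omega_0)^3)$ in $C^2$. Since $s^3\lesssim s\omega_0$, this proves \eqref{comm2}.
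\end{proof}

The vector $m$ is defined only up to sign, but every expression that we integrate below is even in $m$. Let $w=Am=(\curl m)\times m$ be the bend. Then $w$ also satisfies \eqref{comm2}, and
\begin{equation}\label{riccati}
(m\cdot\nabla)A=-A^2+\nabla w .
\end{equation}
Let $P=I-m\otimes m$ and $A_0=\frac12P(A+A^T)P$. This matrix is symmetric and annihilates $m$. By Lemma~\ref{l:comm},
\begin{equation}\label{A0}
|A-A_0|\lesssim|\curl m|\lesssim\omega,\qquad|A|\,|\curl m|\lesssim\omega^2 .
\end{equation}

\subsection{Compactness}

Let $F(A)$ be an odd function, smooth for $A\ne0$, with $|D^jF|\lesssim|A|^{1-j}$ for $j\le2$. Its \emph{production} is $\Pi_F(A)=(\tr A)F(A)-DF(A):A^2$.

\begin{lemma}[Entropy balance]\label{l:entropy}
For Lipschitz $\zeta\ge0$ with compact support in $U$,
\[
\Big|\int\zeta\chi\,\Pi_F(A_0)\Big|\lesssim\int\zeta\omega^2+|\nabla\zeta|\,\chi|A| .
\]
\end{lemma}
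\begin{proof}
Put $\mathcal K=DF(A)$. By \eqref{riccati}, $\dv(F(A)m)=\Pi_F(A)+\mathcal K:\nabla w$. Multiply by $\zeta\chi$ and integrate. By \eqref{A0}, replacing $\Pi_F(A)$ by $\Pi_F(A_0)$ costs $O(\zeta\omega^2)$. By \eqref{chi}, so does any term bounded by $\zeta|\nabla\chi||A|$.

For the term in $\nabla w$, write $\mathcal K=\mathcal K_r+(\mathcal K-\mathcal K_r)$, and integrate the first part by parts. By \eqref{comm1},
\[
|\mathcal K-\mathcal K_r|+r|\nabla\mathcal K_r|\lesssim\osc_{\BB_r(x)}\mathcal K\lesssim\min\{1,\omega/|A|\}.
\]
With \eqref{comm2}, the terms $(\mathcal K-\mathcal K_r):\nabla w$ and $|\nabla\mathcal K_r||w|$ are both $O(\omega^2)$. When the derivative falls on $\zeta\chi$ we use $|w|\le|A|$.
\end{proof}

For $A_0$ put $a=|A_0|$ and $k=G/a^2\in[-\frac12,\frac12]$. Then $H^2=a^2(1+2k)$ and $\sigma^2=a^2(1-2k)$. Along the flow $\dot A_0=-A_0^2$,
\begin{equation}\label{flow}
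\dot H=-a^2,\qquad\dot a=-Ha(1-k),\qquad\dot k=Hk(1-2k).
\end{equation}
We extend $H$, $a$ and $k$ to all matrices by $H=\tr A$, $a=|A|$ and $2k=H^2/a^2-1$. For $\Lambda\geq1$ and $t=a/\Lambda$, consider
\[
F_1=H(2k-1),\qquad F_2=\frac{H(1-k)^2}{1+t}.
\]
Both satisfy the hypotheses on $F$, uniformly in $\Lambda$. From \eqref{flow} we compute, at $A_0$,
\begin{align*}
\Pi_{F_1}&=4a^2k^2(1-2k)=:\Pi\ge0,\\
\Pi_{F_2}&=\frac{2a^2k^2(1-k)(4k-1)}{1+t}+a^2(1+2k)(1-k)^3\frac t{(1+t)^2}.
\end{align*}
The first term of $\Pi_{F_2}$ is at least $-2\Pi$, and $k^2(1-2k)+(1+2k)\gtrsim1$. Hence
\begin{equation}\label{positive}
\Pi_{F_2}+3\Pi_{F_1}\gtrsim\Pi+\frac{a^2t}{(1+t)^2}\gtrsim\Pi+\Lambda(a-\Lambda)_+ .
\end{equation}

\begin{proposition}[Weak $L^2$ bound]\label{p:weak}
Suppose $\int_U\omega_r^2\le C_*$, and let $U_0\Subset U$. Then
\[
\int_{U_0}\chi\Pi+\sup_{\Lambda\ge1}\Lambda\int_{U_0}(|\nabla N_r|-\Lambda)_+\le C(C_*,U_0,U).
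\]
\end{proposition}
\begin{proof}
Let $U_s$ be the $s$-neighbourhood of $U_0$, and $\Phi(s)=\int_{U_s}\chi|A|$. Lemma~\ref{l:entropy}, \eqref{positive} and \eqref{A0} give, for small $s<s'$,
\begin{equation}\label{cacc}
\int_{U_s}\chi\big(\Pi+\Lambda(|A|-2\Lambda)_+\big)\le CC_*+\frac{C\Phi(s')}{s'-s}.
\end{equation}
Here we used $\Lambda(C\omega-\Lambda)_+\lesssim\omega^2$. Taking $\Lambda=2C/(s'-s)$ gives
\[
\Phi(s)\le\tfrac12\Phi(s')+\frac{C'(1+C_*)}{s'-s}.
\]
Iterating along radii with geometrically decreasing gaps of ratio $3/4$ bounds $\Phi(s)$ for small $s$. We insert this bound in \eqref{cacc}. Finally, $|\nabla N_r|\le\sqrt2\chi|A|+C\omega$ by \eqref{chi} and \eqref{comm1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gamma}(1)]
Call $r\in(\e,1/L)$ \emph{good} if $\int_U\omega_r^2\le C_*$. By \eqref{carleson}, good scales exist when $C_*$ is large. Along any sequence of good scales, $N_r$ is bounded in $W^{1,3/2}_{\rm loc}(U)$ by Proposition~\ref{p:weak}, and $\|N_r-M_\e\|_{L^2(U)}\lesssim r\sqrt L\to0$. Exhausting $\Omega$ and using $\|\dist(M_\e,\PP)\|_2\to0$, we obtain a subsequence with $M_\e\to M$ in $L^2(\Omega)$ and $M\in\PP$ almost everywhere.

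The functional in Proposition~\ref{p:weak} that involves $\nabla N_r$ is convex. So the bound passes to the limit, and $\nabla M\in L^{2,\infty}_{\rm loc}$.

The tensor $\chi\,m\otimes A$ equals $\nabla N_r$ times a bounded coefficient that converges in measure. Therefore
\begin{equation}\label{weakconv}
\chi\,m\otimes A\rightharpoonup(m\otimes A)[M]\quad\text{in }L^{3/2}_{\rm loc}(U),
\end{equation}
where the right side is computed from $M$. By Lemma~\ref{l:comm},
\begin{equation}\label{curlzero}
\int_U\chi|\curl m|\lesssim\int_Ur^{1/2}\omega^{3/2}+r\omega^2\to0 .
\end{equation}
So the limit $A$ is symmetric, and $M\in\TT(\Omega)$.
\end{proof}

\section{Structure of limit configurations}\label{s:structure}

Throughout this section $M\in\TT(\Omega)$, and $m$, $A$ and $P$ are computed from $M$.

\subsection{Rays and their flux}

Associate with $x$ the line $\ell(x)$ through $x$ parallel to $m(x)$. Disintegrate Lebesgue measure as $dx=\int\mathcal L_\ell\,d\nu(\ell)$, where $\mathcal L_\ell$ is carried by $\{x\in\ell:\ell(x)=\ell\}$. We orient each line measurably and let $t$ be arc length on it.

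\begin{lemma}[Rays]\label{l:rays}
For $\nu$-a.e.\ line, $\mathcal L_\ell=J\,dt$ with $J$ continuous. On $\{J>0\}$ the matrix $A$ has constant eigenvectors, and $\kappa_i=1/(t-t_i)$ for some $t_1,t_2\in\R\cup\{\infty\}$. On each component of $\{J>0\}$ the function $J$ is a multiple of $|(t-t_1)(t-t_2)|$, with infinite factors omitted. Each end of a component is on $\partial\Omega$ or is one of the focal points $t_i$.
\end{lemma}
\begin{proof}
Let $\beta$ be a smooth function on oriented lines that changes sign with the orientation. The field $\beta(\ell(x))\,m(x)$ is a smooth function of $(x,M(x))$. Since $Am=0$, its divergence is $\beta H$. So
\[
\int\beta(\ell(x))\,(m\cdot\nabla\zeta+H\zeta)\,dx=0
\]
for all test functions $\zeta$. Thus $\mathcal L_\ell'=H\mathcal L_\ell$ on almost every line. Hence $\mathcal L_\ell=J\,dt$, with $J\in W^{1,1}_{\rm loc}$ and $J'=HJ$.

Fix $s\in\R$, and consider $X(x)=x+sm(x)$ on the set where $J>0$ at both $x$ and $X(x)$. By the disintegration, $X$ and its inverse preserve null sets, and $m\circ X=m$ almost everywhere. Up to a null set, $m$ coincides with $C^1$ maps on countably many pieces. The chain rule on these pieces gives
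\[
A(X(x))(I+sA(x))=A(x).
\]
By Fubini's theorem this holds for almost every pair of points of $\{J>0\}$ on almost every line. That is the claim about $A$. The claims about $J$ follow from $J'=HJ$ and continuity.
\end{proof}

We call the components of $\{J>0\}$ \emph{rays}. An \emph{end} will always mean an end inside $\Omega$. A Lebesgue null set meets almost every ray in a null set. Along a ray,
\begin{equation}\label{conserved}
j=\sigma J\ \text{ and }\ GJ\ \text{ are constant},\qquad(JA)'=GJ\,P .
\end{equation}
We call $j$ the \emph{flux} of the ray. If $j\ne0$, then exactly one curvature blows up at an end, with some principal direction $e$. At that end $JA=je\otimes e$ if it is the initial end, and $JA=-je\otimes e$ if it is the final end. If $j=0$, then $JA$ vanishes at the ends.

Let $\tilde\mu$ be the measure on triples $(p,M,e\otimes e)$ that assigns to every end $p$ of every ray the weight $j\,d\nu$. Let $\mu$ be its marginal in $p$. We will see that this is the measure in \eqref{mu}.

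\begin{lemma}[The flux measure]\label{l:flux}
The measure $\mu$ is locally finite and vanishes on $\HH^1$-null sets, and $G\in L^1_{\rm loc}$. For $U\Subset U'\Subset\Omega$,
\begin{gather}
\Lambda^2|\{|A|>\Lambda\}\cap U|\le\mu(U')+C(U,U')/\Lambda\quad\text{if }\Lambda\dist(U,\partial U')\geq2,\label{tail1}\\
\limsup_{\Lambda\to\infty}2\Lambda^2|\{|A|>\Lambda\}\cap U|\le\mu(\overline U).\label{tail2}
\end{gather}
For every smooth matrix field $\Theta(x,M)$ with compact support in $x$,
\begin{equation}\label{balance}
I(\Theta):=\int(m\cdot\nabla_x\Theta):A\,dx=-\int G\,\Theta:P\,dx-\int e\cdot\Theta e\,d\tilde\mu .
\end{equation}
\end{lemma}
\begin{proof}
At distance $s$ from an end with $j\neq0$ we have $s|A|\to1$ and $J/s\to j$ as $s\to0$. So the part of the ray near this end on which $|A|>\Lambda$ has weight $(1+o(1))j/(2\Lambda^2)$. Fatou's lemma and $A\in L^{2,\infty}_{\rm loc}$ show that $\mu$ is locally finite.

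If $|t_1-t_2|\ge\delta$, then $J\ge js/2$ for $s\le\delta/2$. Comparing volumes, such rays contribute at most $Cr$ to $\mu(\BB_r(p))$ for small $r$. Letting $\delta\to0$ shows that $\mu$ vanishes on $\HH^1$-null sets.

A ray with $G>0$ has no focal point in one direction. In that direction it continues to the boundary, with $J\ge(GJ)s^2$ after distance $s$. Comparing volumes again, $\int GJ\,d\nu\le C(U,U')$, the integral being over such rays that meet $U$. For a ray with $G<0$ we have $\int|G|J\,dt\le j$. On rays without an end in $U'$, the matrix $A$ is bounded in $U$. Hence $G\in L^1(U)$.

A point with $|A|>\Lambda$ lies within $\sqrt2/\Lambda$ of an end of its ray. At distance $s$ from an end, $J\le js+(GJ)_+s^2$. This gives \eqref{tail1}, and dominated convergence gives \eqref{tail2}. Finally, \eqref{balance} follows from \eqref{conserved} by integrating by parts along each ray.
\end{proof}

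Call $\Theta$ a \emph{calibration} if it is as in Lemma~\ref{l:flux} and is symmetric and traceless, with $\Theta m=0$ and operator norm at most $1$. The pair $(p,M)$ determines the line. By Lemma~\ref{l:rays} it therefore determines $e\otimes e$, for $\tilde\mu$-almost every end. So the field $2e\otimes e-P$ can be approximated in $L^1(\tilde\mu)$ on compact sets by calibrations, and \eqref{balance} gives
\begin{equation}\label{dual}
\mu(\Omega)=\sup\{|I(\Theta)|:\Theta\text{ is a calibration}\}.
\end{equation}

\subsection{Rectifiability}

Let $\tilde\mu_p$ be the conditional probability of $(M,e\otimes e)$ given $p$.

\begin{lemma}[Positive density]\label{l:density}
For $\mu$-a.e.\ $p$ we have $\limsup_{r\to0}\mu(\BB_r(p))/r>0$.
\end{lemma}
\begin{proof}
We first show that $\tilde\mu_p$ is not a Dirac mass. Let $\psi(\xi)$ be a cubic form divided by $|\xi|^2$. Then $\nabla\psi(m)$ is a smooth function of $M$, and $D^2\psi(m)m=0$. If $e_1$ and $e_2=m\times e_1$ are principal directions, then
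\[
\curl\big(\nabla\psi(m)\big)=\sum_i\kappa_i\,e_i\times D^2\psi(m)e_i=(\kappa_1-\kappa_2)\,\big(e_1\cdot D^2\psi(m)e_2\big)\,m .
\]
The right side is $(\Theta_\psi:A)m$, where $\Theta_\psi(M)$ is the symmetric traceless tensor on $m^\perp$ defined by $e\cdot\Theta_\psi e=e\cdot D^2\psi(m)(m\times e)$. A curl is divergence-free, so $I(\zeta\Theta_\psi)=0$ for every test function $\zeta(x)$. By \eqref{balance},
\[
\int e\cdot D^2\psi(m)(m\times e)\,d\tilde\mu_p=0\quad\text{for all such $\psi$ and $\mu$-a.e.\ }p .
\]
This fails for a Dirac mass, as the cubic form $(\xi\cdot m)(\xi\cdot e)(\xi\cdot m\times e)$ shows.

Now let $E$ be a compact set of points at which both $\mu(\BB_r(p))$ and $\int_{\BB_r(p)}|G|$ are $o(r)$. The second condition holds $\HH^1$-a.e., so it suffices to prove $\mu(E)=0$.

Rays with no end in $\BB_{\Lambda r}(p)$ have $|A|\lesssim1/(\Lambda r)$ in $\BB_r(p)$, for $\Lambda\ge2$. On the other rays we use $|A|\le\sigma+\sqrt{2|G|}$, and the integral of $\sigma$ over their part in $\BB_r(p)$ is at most $2r\mu(\BB_{\Lambda r}(p))$. Letting $r\to0$ and then $\Lambda\to\infty$ gives
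\[
\delta_r(p):=r^{-2}\int_{\BB_{3r}(p)}|\nabla M|\to0\quad\text{for }p\in E .
\]

Let $g$ be the maximal function of $|\nabla M|$, localised near $E$. Then $|\{g>\Lambda/r\}|\lesssim r^2/\Lambda^2$. Consider the rays with an end $p\in E$ and with $|t_1-t_2|\ge4r$. The part of such a ray at distance between $r$ and $2r$ from $p$ has weight at least $jr^2/2$. So, apart from rays of total flux $O(\Lambda^{-2})$, this part contains a Lebesgue point $x$ at which $M$ takes the value of the ray and $g(x)\le\Lambda/r$. Comparing with the mean over $\BB_{sr}(x)$, for $0<s<1$, we get
\[
\Big|M(x)-\fint_{\BB_{3r}(p)}M\Big|\lesssim s\Lambda+s^{-3}\delta_r(p).
\]
Take $s=\Lambda^{-2}$, let $r\to0$, and then let $\Lambda\to\infty$. It follows that $M$ is $\tilde\mu_p$-almost surely constant for $\mu$-a.e.\ $p\in E$. Then $e\otimes e$ is constant too, and $\tilde\mu_p$ is a Dirac mass. Hence $\mu(E)=0$.
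\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
The first assertion is Lemma~\ref{l:rays}. Since $\dv M=Hm$, the choice $\Theta=\zeta(x)I$ in \eqref{balance} gives $\dv\dv M=2G+\mu$. By Lemma~\ref{l:density}, $\mu$ is carried by a set $\Gamma$ of $\sigma$-finite $\HH^1$ measure. In particular $\mu$ is singular.

\emph{Rectifiability.} Consider the symmetric matrix distribution
\[
\Sigma_{jk}=\tfrac12\delta_{jk}\dv\dv M-\partial_i(m_iA_{jk}).
\]
Since $A$ is symmetric, $\partial_jM_{ik}=m_kA_{ji}+m_iA_{jk}$, and therefore $\partial_k\Sigma_{jk}=0$. By \eqref{balance},
\[
\Sigma=GM\,dx+S\mu,\qquad S(p)=\tfrac12I-\int e\otimes e\,d\tilde\mu_p,\qquad\tr S=\tfrac12 .
\]
By Smirnov's theorem \cite{Sm}, a compactly supported vector measure whose divergence is a measure is a superposition, without cancellation, of tangent measures of Lipschitz curves. Such a measure vanishes on purely unrectifiable sets, and on a rectifiable set it is parallel to the tangent. We apply this to the rows of $\Sigma$ times a cutoff.

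It follows that $\Gamma$ may be taken countably rectifiable, with $\mu=\vartheta\HH^1|_\Gamma$ and $\vartheta>0$, and that the rows of $S$ are parallel to $\tau$. Hence $S=\frac12\tau\otimes\tau$. Evaluating $\tau\cdot S\tau$ gives
\begin{equation}\label{perp}
e\perp\tau\qquad\tilde\mu\text{-a.e.}
\end{equation}

\emph{Blow-up.} For $\mu$-a.e.\ $p$, the flux measures of $M(p+r\,\cdot)$ converge to $\vartheta(p)\HH^1|_{\R\tau}$, and the rescaled $G$ tends to zero in $L^1_{\rm loc}$. By \eqref{tail1}, a subsequence converges to some $M^\infty\in\TT(\R^3)$, with gradients converging weakly in $L^{3/2}_{\rm loc}$. Passing to the limit in $\dv\dv M$ gives $2G^\infty+\mu^\infty=\vartheta(p)\HH^1|_{\R\tau}$. Since $\mu^\infty$ is singular, $G^\infty=0$ and $\mu^\infty=\vartheta(p)\HH^1|_{\R\tau}$.

Thus almost every ray of $M^\infty$ is of one of two kinds. Either it is a complete line with $A=0$, or it is a half-line from the axis on which $A$ is a nonzero multiple of $e\otimes e$. By \eqref{perp} for $M^\infty$, we have $A\tau=0$. So $M^\infty$ is invariant along $\tau$, and $|m\cdot\tau|=\cos\theta$ is constant. Here $\theta>0$, because $\vartheta(p)>0$.

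We now work in the plane $\tau^\perp$, up to null sets. The set $E=\{A\ne0\}$ is a nonempty union of half-lines from the origin, on which the projected director is radial. Almost every point outside $E$ lies on a complete line that avoids $E$ and is parallel to the projected director. This line misses the origin, since a radial director has $A\ne0$. As $E$ is a cone, the line lies in an open half-plane with the origin on its boundary that avoids $E$. On that half-plane $M^\infty$ is constant.

Two different half-planes of this kind cannot overlap, because $M^\infty$ determines the direction of their boundaries. They cannot be opposite, because $E$ is nonempty. So $E$ is the whole plane or a half-plane.

A Sobolev map is continuous on almost every circle. Hence the director on $E$ is $\sin\theta\,e_r\pm\cos\theta\,\tau$ with a fixed sign. If $E$ is a half-plane, the two boundary values must both agree with the constant value outside, which forces $\cos\theta=0$. These are the two forms in the statement. Their fluxes per unit length are $2\pi\sin^2\theta$ and $\pi$.

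Finally, take $\Theta=\zeta(x)\beta(M)I$ in \eqref{balance}, with $\beta$ smooth, and pass to the limit in the blow-up. The law of $M$ under $\tilde\mu_p$ equals the corresponding law for $M^\infty$. That is,
\begin{equation}\label{uniform}
\text{under }\tilde\mu_p,\ M\text{ is uniformly distributed on }\{m\otimes m:|m\cdot\tau|=\cos\theta\}.
\end{equation}
So $\theta$ does not depend on the subsequence, and $\vartheta(p)$ then determines which form occurs. On $\Gamma_{1/2}$, \eqref{uniform} holds with $\theta=\pi/2$.
\end{proof}

\section{$\Gamma$-convergence}\label{s:gamma}

\subsection{The lower bound}

We may assume $\EE_\e(u_\e,M_\e)\le CL$, so that $M\in\TT(\Omega)$. Fix a calibration $\Theta$, supported in $U\Subset\Omega$. By \eqref{coerc}, \eqref{Nbounds} and \eqref{dual}, part (2) of Theorem~\ref{t:gamma} follows once we prove
\begin{equation}\label{goal}
|I(\Theta)|\le\liminf\frac{\|\nabla N\|_2^2}{2L}.
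\end{equation}
We return to the notation of Section~\ref{s:apriori}, so that $m$ and $A$ come from $N_r$. Let $r$ be a good scale. We evaluate $\Theta$ at $(x,m\otimes m)$.

\emph{Step 1: an almost conserved flux.} Define
\[
V=(\Theta:A)m-\Theta w,\qquad\text{that is,}\qquad V_k=(m_k\Theta_{ij}-m_j\Theta_{ik})\partial_jm_i .
\]
The coefficient is antisymmetric in $j$ and $k$, so $\dv V$ contains no second derivatives of $m$. Explicitly,
\[
\dv V=(m\cdot\nabla_x\Theta):A+\Theta:\big((\tr A)A-A^2\big)+O\big((1+|A|)|w|\big).
\]
By the Cayley--Hamilton theorem on $m^\perp$, we have $HA_0-A_0^2=GP$. Since $\Theta:P=0$, it follows that
\begin{equation}\label{divV}
\dv V=(m\cdot\nabla_x\Theta):A+O\big((1+|A|)|\curl m|\big).
\end{equation}

Let $\eta$ be small and $T$ large. Define a cutoff $\beta$ by
\[
\beta=1\ \text{ if }r|A|\le\frac\eta T,\qquad\beta=0\ \text{ if }r|A|\ge\eta,\qquad\beta=\frac{\log(\eta/r|A|)}{\log T}\ \text{ otherwise}.
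\]
Write $\mathcal W=\{\eta/T<r|A|<\eta\}$. We use the identity $\int\dv(\chi\beta V)=0$.

By \eqref{weakconv}, the first term of \eqref{divV} contributes $I(\Theta)+o(1)$ as $\e\to0$, uniformly over good scales. By \eqref{curlzero}, the term $|\curl m|$ contributes $o(1)$. By \eqref{chi}, $|\beta V\cdot\nabla\chi|\lesssim\eta r^{-2}\one_{\{0<\chi<1\}}\lesssim\eta\omega^2$. By \eqref{comm2} and Young's inequality,
\[
\beta|A||\curl m|\lesssim\eta\omega^2+\eta^{-1}r^2\min\{g,\eta/r\}^4=:\mathcal R .
\]
Therefore
\begin{equation}\label{step1}
|I(\Theta)|\le\int\chi\,|\Theta:A|\,|m\cdot\nabla\beta|+\Big|\int\chi\,\Theta w\cdot\nabla\beta\Big|+C\int_U\mathcal R+o(1).
\end{equation}

\emph{Step 2: the bend term.} Write the second integral in \eqref{step1} as $\int\mathcal I(x)\,dx$, where $\mathcal I=\rho_r*(\chi\Theta w\cdot\nabla\beta)$. Using $|w|\le|A|$ and \eqref{comm1} gives
\[
|\mathcal I|\lesssim\frac\omega{r\log T}.
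\]
Alternatively, subtract a constant from $\beta$ and integrate by parts in $\BB_r(x)$. By \eqref{comm2} this gives
\[
|\mathcal I|\lesssim\omega(|A|+\omega)\osc_{\BB_r(x)}\beta\lesssim\omega^2,
\]
since $\osc\beta\lesssim\min\{1,\omega/|A|\}$.

If $r\omega\le c\eta/T$ with $c$ small, then either $\beta$ is constant on the ball, or $|A|\ge\omega$ there and $\osc\beta\lesssim\omega/(|A|\log T)$. In that case the second bound gains a factor $1/\log T$. We use the first bound when $r\omega\ge\eta$, and the second otherwise. This yields
\begin{equation}\label{step2}
|\mathcal I|\lesssim\frac{\omega^2}{\eta\log T}+\omega^2\one_{\{c\eta/T\le r\omega\le\eta\}}.
\end{equation}

\emph{Step 3: the main term.} A calibration satisfies $|\Theta:A_0|\le\sigma$. By \eqref{riccati}, \eqref{A0} and \eqref{flow}, on $\mathcal W$
\[
\log T\,|\Theta:A|\,|m\cdot\nabla\beta|\le\sigma|H|(1-k)+C\omega(|A|+\omega).
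\]
Moreover,
\[
\sigma|H|(1-k)=a^2\sqrt{1-4k^2}\,(1-k)\le a^2+a\sqrt\Pi .
\]
By Young's inequality and Proposition~\ref{p:weak},
\begin{equation}\label{step3}
\int\chi\,|\Theta:A|\,|m\cdot\nabla\beta|\le\frac{1+\eta}{\log T}\int_{\mathcal W\cap U}\chi|A|^2+\frac{C(\eta,C_*)}{\log T}.
\end{equation}
Put $\tilde r=Tr/\eta^2$. On $\mathcal W$ we have $1/\tilde r\le\eta|A|$. So \eqref{comm1}, and \eqref{chi} at the scale $\tilde r$, give
\begin{equation}\label{band}
(\sqrt2-C\eta)|A|\le|\nabla(N_r-N_{\tilde r})|+C(\omega_r+\omega_{\tilde r})\quad\text{on }\mathcal W .
\end{equation}

\emph{Step 4: averaging over scales.} We integrate \eqref{step1} over the good scales with respect to $dr/r$. By \eqref{carleson}, these scales have measure at least $(1-C/C_*-o(1))L$. Plancherel's theorem gives
\[
\int_\e^{1/L}\int_U|\nabla(N_r-N_{\tilde r})|^2\,\frac{dr}r\le\big(\log(T/\eta^2)+C\big)\|\nabla N\|_2^2 .
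\]
Since $\int_0^\infty r^2\min\{g,\eta/r\}^4\,dr/r\lesssim\eta^2g^2$, the term $\mathcal R$ contributes $O(\eta L)$.

Push the measure $L^{-1}\omega_r^2\,dx\,dr/r$ forward to $[0,1]$ by the map $\min\{r\omega_r,1\}$. Along a subsequence that realises the lower limit in \eqref{goal}, the resulting measures converge weakly to a finite measure $\varsigma$. Combining \eqref{step1}--\eqref{band}, dividing by $L$ and letting $\e\to0$, we obtain
\begin{multline*}
\Big(1-\frac C{C_*}\Big)|I(\Theta)|\le(1+C\eta)\frac{\log(T/\eta^2)+C}{\log T}\liminf\frac{\|\nabla N\|_2^2}{2L}\\
+\frac{C(\eta,C_*)}{\log T}+C\eta+C\varsigma\big((0,\eta]\big).
\end{multline*}
Let $T\to\infty$, then $\eta\to0$, and then $C_*\to\infty$. This proves \eqref{goal}. \qed

\subsection{The upper bound}\label{s:upper}

By part (2), we only need to bound the upper limit, and we may assume $\FF(M)<\infty$. Place the origin in $\Omega$. For $s<1$, the field $M(s\,\cdot)$ is defined near $\overline\Omega$, and its flux in $\overline\Omega$ is at most $\FF(M)/s$. By a diagonal argument it suffices to treat $M\in\TT(\Omega')$ with $\Omega'\Supset\Omega$, and to prove
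\begin{equation}\label{limsup}
\limsup L^{-1}\EE_\e(u_\e,M_\e)\le K\mu(\overline\Omega).
\end{equation}
The director need not be orientable, and there need not be a global phase. We therefore build the phase separately in small cubes and melt the density near their faces.

\emph{The tensor.} Fix $U$ with $\Omega\Subset U\Subset\Omega'$, and put
\[
g(x)=\sup_{r\ge\lambda}\Big(\fint_{\BB_r(x)}\one_U|\nabla M|^{3/2}\Big)^{2/3}.
\]
Then $|\{g>s\}|\lesssim s^{-2}$, and the values of $g$ at points within $4\lambda$ of each other are comparable. Let $\mathcal G=\overline\Omega\cap\{g\le1/\e\}$. By Poincar\'e's inequality on dyadic balls, $M_\lambda=\rho_\lambda*M$ is $C/\e$-Lipschitz on $\mathcal G$, and $\dist(M_\lambda,\PP)\lesssim\lambda/\e$ there.

Extend $M_\lambda$ from $\mathcal G$ to a bounded, $C/\e$-Lipschitz, symmetric field $M_\e$ of trace one. As $|\Omega\setminus\mathcal G|\lesssim\e^2$, we have $M_\e\to M$ in $L^2$ and $\e^{-2}\int W(M_\e)\lesssim1$. The set $\Omega\setminus\mathcal G$ contributes $O(1)$ to $\int|\nabla M_\e|^2$.

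On $\mathcal G$, split $\nabla M$ into the parts where $|A|\le1/\e$ and where $|A|>1/\e$. The mollification of the second part is $O(1/\e)$ on $\mathcal G$ and is $O(\e)$ in $L^1$. So it is bounded in $L^2(\mathcal G)$. By \eqref{tail2},
\[
\int_{U\cap\{|A|\le1/\e\}}|A|^2\le\int_0^{1/\e}2s\,|\{|A|>s\}\cap U|\,ds\le(\mu(\overline U)+o(1))L .
\]
Here $U$ can be replaced by any smaller neighbourhood of $\overline\Omega$. Hence
\[
\frac K2\int_\Omega|\nabla M_\e|^2\le K\mu(\overline\Omega)L+o(L).
\]

\emph{The phase.} Tile space by cubes of side $d=\lambda\e^{-2}$. Let $D$ be a cube that meets $\mathcal G$, and let $\BB$ be the concentric ball of radius $2d$. By the Sobolev--Poincar\'e inequality there is a unit vector $n$ with
\[
\fint_\BB|M-n\otimes n|^3\lesssim(d/\e)^3 .
\]
Put $\tilde m=\Psi_n(M)$. Its curl vanishes almost everywhere on $\{M\in\mathcal U_n\}$. H\"older's inequality then gives
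\[
\Big(\fint_\BB|\curl\tilde m|^{6/5}\Big)^{5/6}\lesssim\e^{-1}(d/\e)^{1/2}.
\]
On a ball, the curl has a bounded right inverse from divergence-free fields in $L^{6/5}$ to $W^{1,6/5}\subset L^2$ \cite{CM}. So there is a function $\phi^D$ with
\[
\Big(\fint_\BB|\tilde m-\nabla\phi^D|^2\Big)^{1/2}\lesssim(d/\e)^{3/2}\le\lambda,
\]
where we used $\lambda\le\e^9$.

In $D$ put $\phi=\rho_\lambda*\phi^D$, and write $\nabla\phi=\tilde m_\lambda+z$. Then
\[
\fint_D\big(\lambda^{-2}|z|^2+|\nabla z|^2\big)\lesssim1,\qquad\|z\|_{L^\infty(D)}\lesssim\lambda\e^{-3}\to0 .
\]
At $x\in\mathcal G\cap D$ we have $|\nabla\tilde m_\lambda|\lesssim1/\e$ and $|M_\lambda(x)-n\otimes n|\lesssim d/\e$. Since $M=\tilde m\otimes\tilde m$ wherever $M\in\mathcal U_n$, we also have
\[
|M_\lambda-\tilde m_\lambda\otimes\tilde m_\lambda|(x)\lesssim\fint_{\BB_\lambda(x)}|M-M_\lambda(x)|^2\lesssim\lambda^2/\e^2\le\lambda .
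\]
Summing over the cubes, we find that $\frac12\le|\nabla\phi|\le2$ on $\mathcal G$, and
\begin{equation}\label{phase}
\int_{\mathcal G}|M_\e-\nabla\phi\otimes\nabla\phi|^2\lesssim\lambda^2,\qquad\int_{\mathcal G}|D^2\phi|^2\lesssim\e^{-2}.
\end{equation}

\emph{The density.} Consider the set of points where $g\le c/\e$, with $c$ small, and whose distance from the faces of the cubes is at least $2\lambda$. Let $\chi$ be the mollification of its indicator at scale $\lambda$. In $\Omega$, the function $\chi$ vanishes outside $\mathcal G$ and near the faces. Also $|D^j\chi|\lesssim\lambda^{-j}$, and $|\Omega\cap\{\chi\ne1\}|\lesssim\e^2+\lambda/d\lesssim\e^2$. Define
\[
u_\e=\tfrac2{\sqrt3}\,\chi\cos(q\phi).
\]
By \eqref{phase} and $q\lambda^2=\e$, the last term of \eqref{excess} is bounded by a constant times
\[
\lambda^{-2}\big(\lambda^2+q^{-2}\e^{-2}+q^{-2}\lambda^{-2}\e^2+q^{-4}\lambda^{-4}\e^2\big)\lesssim1 .
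\]
Finally,
\[
f(u_\e)=\tfrac16(1-\chi^2)^2+p_1(\chi)\cos2q\phi+p_2(\chi)\cos4q\phi,
\]
where $p_1$ and $p_2$ are polynomials that vanish at $0$. The first term has integral $O(\e^2)$. One integration by parts along $\nabla\phi/|\nabla\phi|^2$ bounds the integrals of the others by $Cq^{-1}(\e^2/\lambda+1/\e)=o(\e^2)$.

This proves \eqref{limsup} and completes the proof of Theorem~\ref{t:gamma}. The same estimates show that this sequence satisfies \eqref{limsup} on every convex subdomain of $\Omega$. \qed

\section{Toric focal conic domains}\label{s:toric}

\begin{lemma}[Uniqueness]\label{l:unique}
If $M\in\TT(\Omega')$ and $M=M^*$ in $\Omega'\setminus\overline\Omega$, then $M=M^*$ in $\Omega'$.
\end{lemma}
\begin{proof}
If $M=M^*$ on a measurable set, then their gradients agree almost everywhere on it. By Lemma~\ref{l:rays}, the rays of $M$ and $M^*$ through almost every point of this set have the same line and the same focal points. So they coincide. The rays of $M^*$ foliate space smoothly away from a closed null set. By Fubini's theorem we obtain the following principle: the equality $M=M^*$ extends to almost every ray of $M^*$ on which it holds on a set of positive length.

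The principle first gives $M=M^*$ outside the cylinders, where the rays are vertical. It also gives $M=M^*$ on the rays inside the cylinders that leave $\overline\Omega$. These include all rays that start from a circle $\partial D_j$ in a nearly vertical direction. Their flux has positive density with respect to arc length on the circle, and their directions are normal to the circle.

Hence $\HH^1$-a.e.\ point $p$ of the circle belongs to the defect set $\Gamma$ of $M$, with $\tau$ tangent to the circle and $\theta=\pi/2$. By \eqref{uniform}, almost every line through $p$ normal to the circle carries a ray of $M$ that ends at $p$.

Almost no such ray can point out of the cylinder, since $m$ is vertical there. So these rays point into the cylinder. There they run along rays of $M^*$, and $M=M^*$ on a piece of positive length. Almost every ray of $M^*$ in the cylinder arises in this way. A second application of the principle finishes the proof.
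\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:toric}]
By \eqref{coerc} and Remark~\ref{r:glue}, the excess energies of the data on $\Omega$ and on $\Omega'\setminus\overline\Omega$ are both at least $-o(1)$. Their sum is at most $CL$, so each is at most $CL+o(1)$. By minimality, $\EE_\e(u_\e,M_\e)\le CL+o(1)$ on $\Omega$.

Extend $(u_\e,M_\e)$ to $\Omega'$ by the data. By Remark~\ref{r:glue}, the proof of Theorem~\ref{t:gamma}(1) applies in $\Omega'$. So every subsequence has a further subsequence converging to some $M\in\TT(\Omega')$ that equals $M^*$ outside $\Omega$. Lemma~\ref{l:unique} gives $M=M^*$, and hence the whole family converges.

Theorem~\ref{t:gamma}(2) now gives $\liminf L^{-1}\EE_\e(u_\e,M_\e)\ge K\FF(M^*)$. If the data are those of Section~\ref{s:upper}, then they are themselves competitors and satisfy \eqref{limsup} on $\Omega$. The circles lie inside $\Omega$, and each axis meets $\partial\Omega$ in two points. So the flux measure of $M^*$ does not charge $\partial\Omega$, and the two bounds agree.
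\end{proof}

\end{document}
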